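\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title{Limit-quasiperiodic lattice gases with Bragg peaks that move continuously with temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The satellite reflections of an incommensurate crystal move when the temperature changes. We construct, in every dimension $d\ge2$, a lattice gas with finitely many species and a nearest neighbour interaction that has this property. At every sufficiently low temperature, all translation invariant Gibbs states share a strong Bragg peak. Its position follows an incomplete devil's staircase: the moving component is a monotone Lipschitz function of the temperature, locks at dyadic rationals, and is irrational on a set of positive measure. The free energy is non-analytic on a set of temperatures of positive measure. The proof carries a wave on a $2$-adic hierarchy of tiles, and develops a Pirogov--Sinai theory for a Cantor set of competing nonperiodic phases.
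\end{abstract}

\section{Introduction}

Aperiodic crystals are commonly described as sections through a periodic structure in the product of physical space with an internal space. Baake, Moody and Schlottmann \cite{BMS} showed that this description reaches hierarchical tilings, and yields their Bragg spectra, once the internal space may have $p$-adic factors. It fixes the positions of the peaks once and for all. In modulated crystals, however, these positions depend on the temperature \cite{JCB}. The accepted picture is an \emph{incomplete devil's staircase} \cite{Aubry,Bak}: the wave number varies continuously, locks at a dense set of rational values, and is irrational on a set of temperatures of positive measure.

This picture rests mainly on ground states of atomic chains and on mean field theory. For short range lattice models, series expansions \cite{FiS} and simulations \cite{NHL} show sequences of periodic phases. On the rigorous side, Mi\c{e}kisz \cite{M90} found a model whose period grows without bound as the temperature tends to zero. Nonperiodic Gibbs states were constructed for exponentially decaying interactions in three dimensions \cite{EMZ}, and by Mi\c{e}kisz and Taati \cite{MT} for a finite range interaction in four dimensions; see \cite{M26} for a recent list of problems. In those two models, the ordered structure is a ground state that does not depend on the temperature. We know of no finite range model with finitely many species and finite couplings, in any dimension, for which a Bragg peak has been shown to move continuously with temperature. In the plane, one does not even expect it. Floating phases are believed to have only algebraically decaying order there \cite{Bak}, and it has been conjectured that all pure phases are periodic \cite[Section 1.3]{CDIV}.

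Our aim is to show that an incomplete devil's staircase does occur, in every dimension $d\ge2$.

Let us fix the setting. A configuration $x$ assigns one of finitely many species $x_v$ to each $v\in\ZZ^d$. A \emph{nearest neighbour lattice gas} is given by a Hamiltonian
\[
 H(x)=\sum_v V_0(x_v)+\sum_v\sum_{l=1}^d V_l(x_v,x_{v+e_l})
\]
with real valued functions $V_l$ that do not depend on the temperature $T=1/\beta$. Gibbs states are defined as usual \cite{Georgii}. The reduced free energy is $\psi(\beta)=-\lim L^{-d}\log\sum_xe^{-\beta H(x)}$, where $x$ runs over the configurations on a torus of side $L$. If each species has a scattering strength $g$ of modulus one, the \emph{diffraction measure} of a translation invariant state $\mu$ is the probability measure $\hat\gamma$ on $\RR^d/\ZZ^d$ with
\[
 \int e^{2\pi i\,q\cdot v}\,d\hat\gamma(q)=\int g(x_v)\overline{g(x_0)}\,d\mu(x),\qquad v\in\ZZ^d .
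\]
Its atoms are the Bragg peaks.

\medskip\noindent\textbf{Theorem.} \emph{For every $d\ge2$, there are a nearest neighbour lattice gas on $\ZZ^d$, scattering strengths $g$, an irrational number $\xi$, a temperature $T_0>0$ and a function $\alpha:(0,T_0)\to(0,1)$ with the following properties.}
\begin{enumerate}
\item[(i)] \emph{For $T<T_0$, the diffraction measure of every translation invariant Gibbs state has an atom of mass at least $9/10$ at $(\alpha(T),\xi,0,\dots,0)$.}
\item[(ii)] \emph{The function $\alpha$ is nondecreasing and Lipschitz continuous, and $\alpha(T)/T$ has a positive limit as $T\to0$. The temperatures at which $\alpha$ is irrational fill a proportion of $(0,T)$ that tends to $1$ as $T\to0$.}
\item[(iii)] \emph{Every sufficiently small positive dyadic rational is the value of $\alpha$ on an open interval, and this interval contains a temperature at which $\psi$ is not differentiable. The temperatures at which $\psi$ is not analytic form a set of positive Lebesgue measure.}
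\end{enumerate}

In particular, the free energy of a nearest neighbour model need not be piecewise analytic. Pathological phase diagrams are familiar for interactions of very long range \cite{Israel}.

Sections 2 to 4 construct the model, and Sections 5 to 8 analyse it. Several ideas are borrowed. Self-simulating tiles with growing blocks, their ability to fill holes, and the removal of errors island by island come from Durand, Romashchenko and Shen \cite{DRS}, following G\'acs \cite{Gacs}. Prescribing a density by computation and turning it into entropy goes back to Hochman and Meyerovitch \cite{HM}. The need to control fluctuations of pattern counts was identified by Mi\c{e}kisz \cite{M97}. We count defects in the manner of Fr\"ohlich and Spencer \cite{FrS}, compare two samples as in van den Berg \cite{vdB}, and separate stable from unstable phases in the spirit of Zahradn\'{\i}k's version \cite{Z} of Pirogov--Sinai theory \cite{PS}.

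We use the maximum norm, write $B(v,r)$ for balls in $\ZZ^d$, and put $B(r)=B(0,r)$ and $(S_vx)_u=x_{u+v}$. Constants $C$ depend only on $d$ and on the tiles.

\section{A limit-quasiperiodic hierarchy}

Let $n_0$ be a large integer, and put
\[
 K_n=16^{\lceil\sqrt{n+n_0}\,\rceil},\qquad N_n=K_n^2,\qquad L_0=1,\qquad L_{n+1}=N_nL_n .
\]
Thus $N_n$ outgrows every polynomial in $n+n_0$, while $N_n=e^{O(\sqrt n)}$ and $\log L_n$ is of order $n^{3/2}$. The position of a site in nested grids of meshes $L_n$ is a $d$-tuple of $2$-adic integers. We add a phase on the circle, which gives an internal variable of the mixed type considered in \cite{BMS}.

A \emph{parameter} is a sequence $a=(a_0,a_1,\dots)$ of integer \emph{digits} $0\le a_n<N_n$. Define
\[
 \alpha_a=\sum_n\frac{a_n}{L_{n+1}},\qquad
 t_a=\alpha_a+\sum_n\frac{a_n}{L_{n+1}^2},\qquad
 \xi=\sum_n\frac1{K_nL_n},
\]
and $q_a=(\alpha_a,\xi,0,\dots,0)$. The binary expansion of $\xi$ has ever longer gaps, so $\xi$ is irrational. Both $\alpha_a$ and $t_a-\alpha_a$ are nondecreasing in the lexicographic order, and
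\begin{equation}\label{gap}
 |t_a-t_{a'}|\ge\tfrac12L_{n+1}^{-2}\qquad\text{if $a$ and $a'$ first differ in digit $n$.}
\end{equation}
We identify $a$ with $t_a$, so that the parameters form a Cantor set $\KK\subset[0,2]$. The map $t_a\mapsto\alpha_a$ extends to a nondecreasing $1$-Lipschitz function $A$ on $[0,2]$ that is locally constant off $\KK$. Its values on the gaps of $\KK$ are the dyadic rationals in $(0,1)$, and $A(t)/t\to1$ as $t\to0$.

A \emph{label of level $n$} consists of digits $a_0,\dots,a_{dn}$, a \emph{phase} $\theta\in\ZZ/K_n\ZZ$, and two integer \emph{loads} $w_1,w_2\in[0,K_n^d]$. A parameter is \emph{compatible} with the label if it begins with these digits. For $i=1,2$, let $Z_{n,i}=\lfloor L_n^dt^i\rfloor$, where $t$ is the compatible parameter whose remaining digits vanish. Since $L_{dn+1}\ge8L_n^d$, every compatible $a$ satisfies
\begin{equation}\label{base}
 0\le L_n^dt_a^i-Z_{n,i}\le2 .
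\end{equation}
Also, $Z_{0,i}=0$ and $0\le Z_{n+1,i}-N_n^dZ_{n,i}\le2N_n^d$.

We now substitute a label $b$ of level $n+1$, with phase $\theta$ and loads $w_i$, by an array of labels $\lambda_n(p,b)$ of level $n$, where $p\in[0,N_n)^d$. They all inherit their digits from $b$. Cut the array into the \emph{cells} $K_nc+[0,K_n)^d$. Phases and loads are zero except where stated.
\begin{itemize}
\item A cell with $c_l\equiv-1$, $0$ or $1$ modulo $K_n/4$ for some $l$ is a \emph{margin cell}. It receives nothing.
\item The lexicographically first $2(2+16^d)$ other cells carry the loads. For each $i$, two of them share the total load $Z_{n+1,i}-N_n^dZ_{n,i}$ of type $i$, their sites being filled in order up to the maximum $K_n^d$. In $16^d$ further cells, the first $w_i$ sites receive load $1$ of type $i$.
\item In the remaining \emph{wave cells}, the phase at $p$ is
\[
 \Bigl\lfloor K_n\Bigl(\frac{\theta}{K_{n+1}}+\frac{p_1}{N_n}\Bigl(a_n+\frac{a_{n+1}}{N_{n+1}}\Bigr)\Bigr)\Bigr\rfloor+p_2 \pmod{K_n}.
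\]
\end{itemize}
This substitution has two properties.
\begin{itemize}
\item[\bf L1] For any function $\phi$ of the labels of level $n$,
\[
 \sum_p\phi(\lambda_n(p,b))=c_0+c_1w_1+c_2w_2 ,
\]
where the $c_i$ depend only on $\phi$ and the digits of $b$, and $|c_i|\le N_n^d\sup|\phi|$. The \emph{content} $Z_{n+1,i}+w_i$ of $b$ is the sum of the corresponding contents of the $\lambda_n(p,b)$.
\item[\bf L2] Substitute a label of level $n$ down to level $0$, and let $\theta_v$, $v\in[0,L_n)^d$, be the resulting phases. For every compatible $a$, there is a real number $\vartheta$ such that the average of $|e^{2\pi i\theta_v/K_0}-e^{2\pi i(\vartheta+q_a\cdot v)}|$ is at most $1/100$.
\end{itemize}
For {\bf L1}, observe that all phases occur equally often in each wave cell, because of the term $p_2$. For {\bf L2}, the phase at a site $p$ of a wave cell, divided by $K_n$, differs from $\theta/K_{n+1}+L_n\,q_a\cdot p$ by at most $4/K_n$ modulo $1$. The other cells fill a proportion $O(1/K_n)$ of the array, with a constant depending only on $d$. So it suffices that $\sum_n1/K_n$ be small, which holds for large $n_0$.

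\section{The tiles}

We shall enforce the substitution by matching rules. Tiles carry \emph{registers} $h_1,\dots,h_d\in\ZZ/3\ZZ$. A \emph{kind} consists of a set $J\subset\{1,\dots,d\}$ of \emph{flags}, possibly a \emph{test} of the form $h_1-h_j=i$ or $h_1-h_j\ne i$, and possibly a \emph{pin} of the form $h_1=i$. Below, we define a kind $\kappa_n(p,b)$ for each $p\in[0,N_n)^d$ and each label $b$ of level $n+1$.

A \emph{tile of level $n$} is a triple $(p,b,h)$ such that $h$ obeys the test and the pin of $\kappa_n(p,b)$, and $h_j=0$ unless $j$ is a flag. Its \emph{address} is $(p,b)$, its kind is $\kappa_n(p,b)$, and its label is $\lambda_n(p,b)$. Tiles $(p,b,h)$ at $v$ and $(p',b',h')$ at $v+e_l$ match if the following rules hold.
\begin{itemize}
\item[\bf R1] $p'\equiv p+e_l$ modulo $N_n$.
\item[\bf R2] $b$ and $b'$ have the same digits, and $b=b'$ unless $p_l=N_n-1$.
\item[\bf R3] $h_j=h'_j$ whenever both tiles have the flag $j$.
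\end{itemize}
Otherwise the bond is \emph{broken}, and its two ends are \emph{defects}. We write $D(x)$ for the set of defects of $x$.

Put $N=N_n$ and $K=K_n$. The kinds $\kappa_n$ will draw, around each \emph{block} $Nz+[0,N)^d$, a circuit that holds tiles of level $n+1$ on $B(z,8)$ and checks that they match. We build it in four steps.

\medskip\noindent\emph{Constraints.} Let $\mathsf M$ be a Turing machine, meant to compute the kinds. The \emph{verifier} is a deterministic one-tape machine whose input consists of $n_0$, $n$, a label $b$ of level $n+1$, and an address and a kind for each $u\in B(z,8)$. It accepts if the addresses are correctly encoded addresses of level $n+1$ obeying {\bf R1} and {\bf R2}, the kinds are those computed from them by $\mathsf M$, and $b$ is the label of the address at $z$.

Each $z\in\ZZ^d$ owns variables of two sorts. The \emph{address variables} are the bits of $b$, the bits of the addresses, and the entries of a square computation table of side $K^{1/4}$. There is one \emph{register variable} for each $u\in B(z,8)$ and each $j$; its value is a kind together with a value of $h_j$. We impose three conditions. The table is an accepting run of the verifier. The register variables have the kinds given in its input, and obey the flags, tests, pins and {\bf R3}. Finally, if $|z-z'|=1$, the address bits and register variables of $z$ and $z'$ that describe the same site $u$ agree.

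If each table entry also records its neighbours, all these conditions amount to lists of forbidden pairs of values for two variables, which may coincide. All variables can be given one finite alphabet $\mathbb A$, depending only on $\mathsf M$ and $d$. In any solution, the address variables are functions of the addresses alone.

\medskip\noindent\emph{A graph.} Replace each variable by a graph whose vertices are the maps $\mathbb A\to\ZZ/3\ZZ$, two maps being adjacent if they differ everywhere. By a theorem of Greenwell and Lov\'asz \cite{GL}, every proper $3$-colouring of this graph is evaluation at one element of $\mathbb A$, followed by a permutation of the colours. We prescribe that the constant map $i$ has colour $i$. Colourings then correspond exactly to values of the variable. To forbid a pair of values $(s,s')$, join the map of the first variable that is $0$ at $s$ and $1$ elsewhere to the map of the second that is $0$ at $s'$ and $2$ elsewhere. Each bit of $b$ can be fixed by prescribing the colour of one more vertex.

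\medskip\noindent\emph{The drawing.} Each vertex owned by $z$ has a \emph{copy} at every \emph{station} $Nz+N\zeta/4$ with $\zeta\in B(4)$. Number the copies owned by $z$ by distinct positive integers $\iota=O(K^{1/2})$, writing $\zeta$, the map and the index of the variable one after another. The numbering is the same for all $z$. A copy $V$ has the position
\[
 X(V)=Nz+N\zeta/4+200\,\iota\,(1,\dots,1),
\]
and $200(\iota+1)<K$ if $n_0$ is large. For $1\le j\le d$ and $i\in\{0,1,2\}$, its $i$th \emph{$j$-sheet} is
\[
 \{v:\ v_j=X_j(V)+40i,\ \ |v_l-X_l(V)|\le3N/8\text{ for }l\ne j\}.
\]
The sites of $j$-sheets get the flag $j$. For $j\ge2$ and copies $V,V'$ at equal or neighbouring stations, the \emph{junction} $(V,V',j)$ consists of the nine sites
\[
 v_1=X_1(V)+40i,\qquad v_j=X_j(V')+40i',\qquad v_l=X_l(V)+120\quad(l\ne1,j),
\]
where $i,i'\in\{0,1,2\}$. An equality junction carries the tests $h_1-h_j=i-i'$, and an inequality junction carries the tests $h_1-h_j\ne i-i'$. We use
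\begin{itemize}
\item the equality junctions $(V,V,j)$, for all $V$ and $j\ge2$;
\item the equality junctions $(V,V',2)$, for copies of one vertex at neighbouring stations;
\item \emph{both} inequality junctions $(V,V',2)$ and $(V',V,2)$, for copies of adjacent vertices at the same station.
\end{itemize}
Where there are no defects, the $i$th sheets of all copies of a vertex thus carry the value $\chi+i$, and $\chi$ is a proper colouring. A prescribed colour is imposed by a pin at the site $i=i'=0$ of $(V,V,2)$, where $V$ is the copy with $\zeta=0$. This site lies in block $z$. The pins are the only place where $\kappa_n(p,b)$ depends on $b$.

We record the spacing for later use. Distinct $j$-sheets are at least $40$ apart, and they are more than $100$ away from the block faces parallel to them. The $40$-neighbourhood of a sheet lies in margin cells. The rim of a sheet in direction $l$ is more than $N/10$ away from all $l$-sheets. A junction site is at least $40$ away from all sheets but the two that contain it.

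\medskip\noindent\emph{The fixed point.} For any $\mathsf M$, the kind $\kappa_n(p,b)$ just described can be computed from $(\mathsf M,n_0,n,p,b)$ in time polynomial in $n+n_0$. Indeed, one reads off from $p$ which copies are concerned, and looks up the constraints between two variables. This uses the transition table of $\mathsf M$, but never runs $\mathsf M$. Kleene's recursion theorem, used as in \cite{DRS}, provides a machine $\mathsf M$ that applies this algorithm to its own description, and so also runs in polynomial time. Labels have polynomial length, and $\lambda_n$ is computable in polynomial time. Hence the verifier halts within $K_n^{1/4}$ steps for all $n$, once $n_0$ is large. We fix this $\mathsf M$ and this $n_0$.

\medskip
A configuration $y$ of level $n+1$ now determines a configuration $\sigma_ny$ of level $n$. Its positions $p$ are those of the standard blocks, its entry $b$ on block $z$ is the label of $y_z$, and its registers come from the colouring defined by $y$. Where this does not give a tile, we use a fixed default tile. Block $z$ of $\sigma_ny$ depends only on $y$ in $B(z,10)$. If $y$ has no defect in $B(z,12)$, this block has no defect, and $y_z$ can be read from it. The converse holds even around a hole.
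\begin{itemize}
\item[\bf T1] Let $x$, of level $n$, have no defect in $B(R)\setminus B(r)$, where $R\ge r+100N$. Then there are $o\in[0,N)^d$ and $y$ such that $x=S_o\sigma_ny$ on $B(R-30N)\setminus B(r+30N)$, and $y$ has no defect in $B(R/N-30)\setminus B(r/N+30)$. If $r\le N$, then $y$ has no defect in $B(R/N-30)$ at all. If $x$ has no defect in $B(R)$, both conclusions hold without holes.
\end{itemize}
The annulus is connected, so by {\bf R1} a translation puts its blocks in standard position. Call $z$ good if the blocks indexed by $B(z,2)$ lie in the annulus. These blocks contain all sheets owned by $z$. So $z$ holds a matching pattern $P_z$ on $B(z,8)$, whose central tile has the label $b$ of block $z$. The patterns of neighbouring good sites agree on their overlap. Put $y_z=P_z(z)$. Then no bond between good sites is broken. If all of $B(z,8)$ is good, following shortest paths from $z$ shows that $P_z$ is a restriction of $y$. This proves everything but the assertion for $r\le N$. In that case, the sites with $|z|=4$ are good, and so are all further ones up to the outer margin. The sites with $|z|=4$ form a connected set, and each holds all of $B(4)$. They therefore agree on a matching pattern on $B(4)$, which we use to define $y$ on $B(3)$.

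From now on, configurations have level $0$ unless stated otherwise. Their holes can be repaired.
\begin{itemize}
\item[\bf T2] If $x$ has no defect in $B(L_{n+2})\setminus B(L_n)$, it can be changed inside $B(L_{n+2}/2)$ so that its set of defects becomes $D(x)\setminus B(L_n)$.
\end{itemize}
Apply {\bf T1} repeatedly. After $i\le n$ steps, the inner radius is at most $L_n/L_i+60$, and the outer one is at least $L_{n+2}/L_i-60$. So step $n+1$ removes the hole. Substituting back gives a configuration that has no defect in $B(L_{n+2}-100L_{n+1})$ and agrees with $x$ there outside $B(100L_{n+1})$. Paste it into $x$.

Similarly, let $x$ have no defect in $B(u,L_{n+1})$. Then $n$ applications of {\bf T1} represent $S_ux$ on $B(L_{n+1}-100L_n)$ as a translate of $\sigma_0\cdots\sigma_{n-1}y$, where $y$ has no defect in $B(100)$. If all offsets $o$ vanish, we call $u+[0,L_n)^d$ a \emph{supertile of level $n$} of $x$, and give it the label of $y_0$. Offsets and tiles are read off uniquely, level by level. We obtain the following.
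\begin{itemize}
\item[\bf T3] A supertile of level $n+1$ splits into supertiles of level $n$, labelled as in Section 2. Supertiles that meet are nested, and adjacent ones of equal level have the same digits. Every site farther than $2L_{n+1}$ from $D(x)$ lies in a supertile of level $n$. At most $e^{C(n+1)^2}$ patterns can occur on a cube of side $L_n$ that is farther than $L_{n+1}$ from $D(x)$.
\end{itemize}
The last bound holds because such a pattern is determined by an offset and boundedly many tiles of level $n$.

We can now define the lattice gas. Each tile of level $0$ gives $2^{w_1}$ species, where $w_1,w_2$ and $\theta$ refer to its label. These species have the scattering strength $g=e^{2\pi i\theta/K_0}$. If $\mathrm{br}(x)$ counts the broken bonds, the Hamiltonian is
\[
 H(x)=\mathrm{br}(x)+\varepsilon\sum_vw_2(x_v),
\]
with a small constant $\varepsilon>0$ to be fixed in Section 6. Summing over the species gives a configuration of tiles the weight
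\begin{equation}\label{weight}
 W_0(x)=\exp\Bigl(-\beta\,\mathrm{br}(x)-\sum_vU_0(S_vx)\Bigr),\qquad
 U_0(x)=\beta\varepsilon\,w_2(x_0)-w_1(x_0)\log2 .
\end{equation}

\section{Mean values}

Thermal fluctuations generate interactions of all ranges. We must show that none of them can profit from the data in the circuits. A \emph{potential} is a series $\Phi=\sum_{j\ge0}\phi_j$, where $\phi_j$ depends only on the tiles in $B(L_j)$, with
\[
 \|\Phi\|=\sum_jL_j^\omega\sup|\phi_j|<\infty .
\]
For a function $f$ on $\KK$, let $\|f\|_*$ be the infimum of the $C^2$-norms of its extensions to $[0,2]$. We shall show that, for a suitable constant $\omega\ge d$, each potential has mean values $\langle\Phi\rangle_a$, linear in $\Phi$, with these properties.
\begin{itemize}
\item[\bf M1] If $Q$ is a supertile of level $n$ of $x$, and $a$ is compatible with its label, then
\[
 \Bigl|\sum_{v\in Q}\Phi(S_vx)-|Q|\,\langle\Phi\rangle_a\Bigr|\le CN_n^d\,\|\Phi\| .
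\]
\item[\bf M2] $\|\langle\Phi\rangle\|_*\le C\|\Phi\|$, and $\langle w_i\rangle_a=t_a^i$.
\end{itemize}

For a function $\phi$ of configurations of level $n$, put
\[
 \mathcal M\phi(y)=\sum_{v\in[0,N_n)^d}\phi(S_v\sigma_ny).
\]
At each level, we consider functions only on configurations without defects in $B(100)$. If $y$ is such a configuration, so are all the $S_v\sigma_ny$ above. If $\phi$ depends on $B(r)$, then $\mathcal M\phi$ depends on $B(\lceil r/N_n\rceil+10)$. So $\mathcal M^{j+1}\phi_j$ and all its further images depend only on $B(11)$.

Among the functions of the tiles in $B(11)$, we single out three spaces. The space $\mathcal A_r$ is spanned by the functions of all addresses and of $r$ fixed registers, with $\mathcal A_{-1}=0$. The space $\mathcal B$ consists of the functions of all labels, kinds and registers. The space $\mathcal L\subset\mathcal B$ consists of the functions of the label at the origin. We claim that
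\begin{equation}\label{nil}
 \mathcal M\mathcal A_r\subset\mathcal B+\mathcal A_{r-1},\qquad \mathcal M\mathcal B\subset\mathcal L .
\end{equation}

For the first inclusion, fix $v$ and a generator $\phi$ of $\mathcal A_r$. The addresses in $\sigma_ny$ are functions of the labels of $y$. Each of the $r$ registers is a function either of the addresses of $y$, or of one kind and one register of $y$. If the second case holds for all of them, $y\mapsto\phi(S_v\sigma_ny)$ lies in $\mathcal B$. Otherwise it lies in $\mathcal A_{r-1}$.

For the second inclusion, let $\phi\in\mathcal B$, and fix the label of $y_0$. This fixes the labels and kinds of $\sigma_ny$ in all the windows $B(v,11)$ with $v$ in block $0$. Indeed, outside this block, the windows meet only margin cells, which have the same digits, and they meet no pins. It remains to see that the sum does not depend on the colouring.

A window that meets no sheet has zero registers. Any other window meets at most one $j$-sheet for each $j$. Group it with the windows obtained by passing to the two parallel sheets of the same copy, independently in each direction $j$ concerned, through shifts by multiples of $40e_j$. By the spacing noted in Section 3, all windows of a group have their centres in block $0$, and show the same labels and flags. Every combination of values on their sheets occurs exactly once. So a group that sees no junction contributes an amount independent of the colouring.

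A group that sees a junction has nine windows, one for each pair $(h_1,h_j)$. At an equality junction, this pair determines the test, so the contribution is again independent of the colouring. If there is a pin, the colour is fixed anyway. At an inequality junction $(V,V',2)$, put $\epsilon=\chi(V)-\chi(V')=\pm1$. The window with values $(h_1,h_2)$ shows the test that excludes the difference $h_1-h_2-\epsilon$. The corresponding group at $(V',V,2)$ lies in the same block and has $-\epsilon$ in place of $\epsilon$. The sum over both groups does not depend on $\epsilon$. This proves (\ref{nil}).

There are $d\,23^d$ registers in $B(11)$. By (\ref{nil}) and {\bf L1}, there is thus a constant $n_*$ such that the sum of $\phi_j$ over a supertile of level $j+n_*$ is an affine function of its loads, with coefficients that depend only on its digits. Contents are additive. Hence, for every supertile $Q$ of level $n\ge j+n_*$,
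\[
 \sum_{v\in Q}\phi_j(S_vx)=c_0|Q|+c_1(Z_{n,1}+w_1)+c_2(Z_{n,2}+w_2),
\]
where the $c_i$ depend only on $a_0,\dots,a_{d(j+n_*)}$, and $|c_i|\le CL_{j+n_*}^d\sup|\phi_j|$. Put
\[
 \langle\phi_j\rangle_a=c_0+c_1t_a+c_2t_a^2 .
\]
Supertiles of every level compatible with $a$ exist: apply $\sigma_0\cdots\sigma_{n-1}$ to the tiles of a wave cell, whose registers vanish. So $\langle\phi_j\rangle_a$ is a limit of averages of $\phi_j$. In particular, it is linear in $\phi_j$ and bounded by $\sup|\phi_j|$, and $\langle w_i\rangle_a=t_a^i$.

By (\ref{base}), the error in {\bf M1} for $\phi_j$ is at most $CN_n^dL_{j+n_*}^d\sup|\phi_j|$. For $n<j+n_*$ this bound is trivial. By (\ref{gap}), the finitely many quadratic polynomials that make up $\langle\phi_j\rangle$ can be joined across the gaps, with $C^2$-norm at most $CL_{d(j+n_*)+1}^4L_{j+n_*}^d\sup|\phi_j|$. Since $\log L_n$ is of order $n^{3/2}$, these products of $L$'s are at most $CL_j^\omega$ for some $\omega$. Summation over $j$ gives {\bf M1} and {\bf M2}.

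\section{Islands of defects}

We work on tori whose side $L$ is one of the $L_n$, always large compared with the scales in use. Put $\ell_k=L_{10k}$. Link two points of a set $D$ if their distance is at most $\ell_{k+1}/4$. A connected component of diameter at most $2\ell_k$ is a \emph{$k$-island} of $D$. If $\nu_j(D)$ is the number of $j$-islands, the \emph{mass} of $D$ is
\[
 m_k(D)=|D|+\sum_{j<k}2^j\nu_j(D).
\]

Let $s_j$ be the largest size of a subset of $D$ with mutual distances greater than $\ell_j$. Such a subset for $\ell_{j+1}$ has at most one point in each $j$-island. Each of its other points has a partner in $D$ at a distance in $(\ell_j,\ell_j+\ell_{j+1}/4]$. Adding the partners shows that $2s_{j+1}\le s_j+\nu_j$. Hence $s_j\le2^{-j}m_k(D)$ for $j\le k$. Since $D$ is covered by $s_j$ balls of radius $\ell_j$, a comparison of volumes gives the following.
\begin{itemize}
\item[\bf I1] A nonempty set has $m_k(D)\ge2^k$. For $n\le10k$, a family of disjoint cubes of side $L_n$, each within distance $L_{n+9}$ of $D$, has at most $\gamma_nm_k(D)$ members, where
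\[
 \gamma_n=2^{-\lfloor n/10\rfloor}(3L_{n+9}/L_n)^d,\qquad \sum_n(n+1)^2N_n^d\,\gamma_n<\infty .
\]
\end{itemize}
The series converges because $N_n=e^{O(\sqrt n)}$.

Let $\Gamma$ be a $k$-island of $D(x)$. Its \emph{base point} $v$ is its lexicographically first point, in a lift to $\ZZ^d$. Its \emph{witness} is the supertile of level $10k+5$ that contains $v+L_{10k+7}e_1$. Witnesses of different $k$-islands are far apart. Witnesses for different $k$ lie at different distances from $D(x)$. So all witnesses are disjoint.

By {\bf T2}, we can remove the defects $\Gamma$ by a change in $B(v,L_{10k+3})$. Fix such a repair, as a translation invariant function of the pattern on $B(v,L_{10k+8})$.

We shall only repair islands that lie in a favourable phase. Suppose that sets $\Sigma_k$ of strings $(a_0,\dots,a_{d(10k+5)})$ are given. A $k$-island is \emph{removable} if the digits of its witness belong to $\Sigma_k$. Let $Y_k$ be the set of configurations with no removable $j$-island for any $j<k$. A repair at scale $k$ does not affect the islands of scale $j\le k$ outside $\Gamma$, nor their witnesses. Repairing all removable $k$-islands therefore maps $Y_k$ to $Y_{k+1}$. This defines a sequence
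\[
 x=x^0,\ x^1,\ x^2,\ \dots,\qquad x^k\in Y_k .
\]

An \emph{excitation} of scale $k$ at $v$ is a pattern on $B(v,L_{10k+8})$ that surrounds a removable $k$-island $\Gamma$ with base point $v$ in some member of $Y_k$. Its mass is $m_k(\Gamma)$, its \emph{mark} is $(k,v)$, and its \emph{ball} is $B(v,\ell_{k+1})$. It \emph{fits} into $y\in Y_{k+1}$ if $y$ shows the repaired pattern and $D(y)$ is farther than $\ell_{k+1}/4$ from $\Gamma$. This depends only on $y$ in the ball.
\begin{itemize}
\item[\bf I2] The members of $Y_k$ that are mapped to a given $y\in Y_{k+1}$ correspond bijectively to the families of excitations of scale $k$ that fit into $y$ and whose islands are more than $\ell_{k+1}/4$ apart.
\end{itemize}
Indeed, write such a family into $y$. For $j\le k$, each $j$-island of the result comes, together with its witness, either from $y$ or from one of the excitations. So the result lies in $Y_k$, and its removable $k$-islands are exactly the inserted ones. The converse is clear from the definitions.

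Thus $x$ is described by $x^k$ and by its excitations of scales below $k$. The ratio $W_0(x)/W_0(x^k)$ is a product with one factor for each excitation, depending on that excitation alone.
\begin{itemize}
\item[\bf I3] There are at most $e^{Cm}$ excitations of mass $m$ with a given mark. At most $\exp\bigl(Cm+C(k+1)^2(L/\ell_k)^d\bigr)$ configurations $y$ on the torus have $m_k(D(y))=m$.
\end{itemize}
To see this, use fixed nested grids of meshes $L_n$. Start with the cubes of side $\ell_k$ that meet the region in question. If a cube of side $L_n$ is farther than $L_{n+1}$ from the defects, or if $n=0$, record its pattern. Otherwise, record that it is to be subdivided, and treat its subcubes in the same way. The records determine the configuration. By {\bf T3}, a record of level $n$ has at most $e^{C(n+1)^2}$ possible values. By {\bf I1}, there are at most $\gamma_nm$ such records, except that the torus needs $(L/\ell_k)^d$ at the top level. Multiplying gives {\bf I3}.

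\section{Free energies of the competing phases}

For $y\in Y_k$, put $W_k(y)=\sum_{x:\,x^k=y}W_0(x)$, and let $\PP_y$ be the probability measure $W_0(x)/W_k(y)$ on these $x$. Define
\[
 \rho_k=e^{-2^k\beta/8},\qquad \delta_k=L_{10k+4}^{-d},\qquad \tau_k=2^k\beta\,\delta_k/100 .
\]
Throughout, $\beta$ exceeds a large constant that does not depend on $k$. We prove two statements by induction on $k$.
\begin{itemize}
\item[\bf F1] On all large tori, for every $y\in Y_k$ and every set $I$ of marks of scales below $k$,
\[
 \PP_y(\text{all marks in $I$ occur})\le\prod_{(j,v)\in I}\rho_j .
\]
\item[\bf F2] There is a potential $U_k$ such that, uniformly in $y\in Y_k$ as $L\to\infty$,
\[
 -\log W_k(y)=\beta\,\mathrm{br}(y)+\sum_vU_k(S_vy)+o(1).
\]
Moreover, $\|U_{j+1}-U_j\|\le C\sqrt{\rho_j}$ for $j<k$.
\end{itemize}
The sets $\Sigma_k$ are chosen along the way. Given $U_k$, define the free energy of the phase $a$, and its excess, by
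\[
 f_k(a)=\langle U_k\rangle_a,\qquad \Delta_k(a)=f_k(a)-\min f_k .
\]
Call $\Sigma_k$ \emph{admissible} if it contains the initial string of every $a$ with $\Delta_k(a)\le\tau_k$, and each of its members is the initial string of some $a$ with $\Delta_k(a)\le3\tau_k$. The \emph{standard} choice takes the initial strings of all $a$ with $\Delta_k(a)\le2\tau_k$. We claim {\bf F1} and {\bf F2} whenever $\Sigma_0,\dots,\Sigma_{k-1}$ are admissible.

For $k=0$, they follow from (\ref{weight}), and $f_0(t)=\beta\varepsilon t^2-t\log2$. Note that {\bf F2} and {\bf M2} imply
\begin{equation}\label{tail}
 \|U_k\|\le C(\beta\varepsilon+1),\qquad \|f_k-f_j\|_*\le e^{-\beta/20}\delta_j^2\quad(j<k).
\end{equation}

\medskip\noindent\emph{Locality.} We begin with a consequence of {\bf F1}. It holds for any translation invariant weights of the excitations for which {\bf F1} is true. Let $O(x)$ be the sum of some function over the excitations of $x$ based at $0$, and suppose that $\EE_yO^2\le\eta^2$ for all $y$. Then $G(y)=\EE_yO$ satisfies
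\begin{equation}\label{loc}
 |G(y)|\le\eta,\qquad |G(y)-G(y')|\le2\eta\,r^{-\omega-1},
\end{equation}
whenever $y,y'\in Y_k$ agree on $B(r)$ and their tori, which may differ, have sides greater than $3(r+2\ell_k)$.

Sample $x$ and $x'$ independently from $\PP_y$ and $\PP_{y'}$, and consider the balls of the excitations of both. Let $\mathcal C$ be the union of those that are connected to the origin by a chain of intersecting balls. If $\mathcal C\not\subset B(r)$, there is such a chain, with distinct marks, whose radii satisfy $\prod2r_i\ge\sum2r_i>r$. At most $\prod(3r_i)^{2d}$ chains have given radii. By {\bf F1},
\[
 \PP(\mathcal C\not\subset B(r))\le r^{-2\omega-2}\sum_{i\ge1}\Bigl(\sum_j2\rho_j(3\ell_{j+1})^{2d+2\omega+2}\Bigr)^i\le r^{-2\omega-2}.
\]
If $\mathcal C\subset B(r)$, exchange $x^j$ and $x'^j$ on $\mathcal C$ for all $j\le k$. For $j=k$, this changes nothing. Every ball lies inside $\mathcal C$ or is disjoint from it. Downward induction on $j$, using {\bf I2}, shows that the new configurations again reduce to $y$ and $y'$, and that exactly the excitations inside $\mathcal C$ have changed owner. The exchange therefore preserves $\mathcal C$ and the product of the weights. It is a measure preserving involution that interchanges $O(x)$ and $O(x')$. The Cauchy--Schwarz inequality on the remaining event gives (\ref{loc}).

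Any function $G$ with the bounds (\ref{loc}) satisfies
\begin{equation}\label{pot}
 \sum_vG(S_vy)=\sum_v\Psi(S_vy)+o(1)\qquad\text{for a potential with }\|\Psi\|\le C\eta .
\end{equation}
Indeed, for a pattern on $B(L_j)$, let $G_j$ be the infimum of $G(y)$ over all $y$ that show it, on tori large enough for (\ref{loc}) with $r=L_j$. Put $\phi_j=G_j-G_{j-1}$, with $G_{-1}=0$, and put $\phi_j=0$ if there is no such $y$. Then $|\phi_0|\le\eta$ and $|\phi_j|\le2\eta L_{j-1}^{-\omega-1}$. Since $L_j=L_{j-1}^{1+o(1)}$, the series $\Psi=\sum\phi_j$ has norm at most $C\eta$. On a torus of side $L$, it differs from $G$ by at most $\eta L^{-\omega-1+o(1)}$, and $\omega\ge d$.

\medskip\noindent\emph{The cost of an island.} Assume {\bf F1} and {\bf F2} for $k$. For $y\in Y_k$, partition the torus into \emph{pieces}: the maximal supertiles among those of level at most $10k$, and the remaining single sites. Choose a compatible parameter $a(Q)$ for each piece $Q$. Single sites count as level $0$ and get any parameter; {\bf M1} holds trivially for them. By {\bf T3}, a piece of level $n<10k$ lies within $2L_{n+2}$ of $D(y)$.

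For $j<k$, no $j$-island of $y$ is removable. Its witness therefore lies in a piece $Q$ with $\Delta_j(a(Q))>\tau_j$, and so $\Delta_k(a(Q))\ge\tau_j/2$ by (\ref{tail}). The witnesses are disjoint, and each contributes at least
\begin{equation}\label{wit}
 L_{10j+5}^d\,\tau_j/2\ \ge\ 2^j\beta
\end{equation}
to $\sum_Q|Q|\Delta_k(a(Q))$. Thus the excess free energy around the unrepaired islands pays for their part of the mass.

Now let $\Sigma_k$ be admissible. Let $y$ have a removable $k$-island $\Gamma$ of mass $m$ and base point $v$, and let $y'$ be the result of repairing it. We claim that
\begin{equation}\label{peierls}
 W_k(y)\le e^{-\beta m/4}\,W_k(y').
\end{equation}
Let $\Lambda$ be the union of the supertiles of level $10k$ of $y'$ that meet $B(v,2L_{10k+3})$. Then $|\Lambda|\le1/\delta_k$. The supertiles of that level that border on $\Lambda$ are also supertiles of $y$, so $\Lambda$ is a union of pieces of $y$. It contains the witnesses of all $j$-islands of $\Gamma$ with $j<k$. By {\bf M1}, (\ref{wit}) and {\bf I1} applied to $\Gamma$,
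\[
 \sum_{u\in\Lambda}U_k(S_uy)\ge|\Lambda|\min f_k+\beta(m-|\Gamma|)-C\|U_k\|m .
\]
Since $\Gamma$ is removable, some $a$ with $\Delta_k(a)\le3\tau_k$ is compatible with its witness. By {\bf T3}, it is compatible with the supertiles of $y'$ that make up $\Lambda$. Using $m\ge2^k$, we get
\[
 \sum_{u\in\Lambda}U_k(S_uy')\le|\Lambda|\min f_k+\tfrac3{100}\beta m+C\|U_k\|m .
\]
For $u\notin\Lambda$, a term $\phi_j$ of $U_k$ can distinguish $S_uy$ from $S_uy'$ only if $j\ge10k+3$ and $|u-v|\le2L_j$. These sites contribute at most $C\|U_k\|$ in all. Finally, $\mathrm{br}(y)-\mathrm{br}(y')\ge|\Gamma|/2$. Hence {\bf F2} gives
\[
 \log W_k(y')-\log W_k(y)\ge\Bigl(\tfrac{47}{100}\beta-C(\beta\varepsilon+1)\Bigr)m .
\]
We fix $\varepsilon\le1/10$ so small that $C\varepsilon\le1/10$, here and in (\ref{global}) below. Then (\ref{peierls}) holds for large $\beta$.

\medskip\noindent\emph{The induction step.} Let $y\in Y_{k+1}$ and $0<s\le1$. Multiply the weight of every excitation of scale $k$ by $s$, and call the resulting measure $\PP_y^s$. Under it, the probability of $x^k$ is proportional to $W_k(x^k)$ times these factors $s$. Deleting the excitations with given marks of scale $k$ is injective once their patterns are known. By {\bf I2}, {\bf I3} and (\ref{peierls}), each such mark costs a factor of at most
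\[
 s\sum_{m\ge2^k}e^{(C-\beta/4)m}\le s\rho_k .
\]
Given $x^k$, the law of $x$ is $\PP_{x^k}$. This proves {\bf F1} for $k+1$, for all the measures $\PP_y^s$.

Differentiating the logarithm of the total weight with respect to $s$ gives
\[
 \log W_{k+1}(y)-\log W_k(y)=\sum_vG(S_vy),\qquad
 G(y)=\int_0^1\PP_y^s\bigl((k,0)\text{ occurs}\bigr)\frac{ds}s .
\]
The probability in the integrand obeys (\ref{loc}) with $\eta=\sqrt{s\rho_k}$, so $G$ obeys it with $\eta=2\sqrt{\rho_k}$. With $\Psi$ from (\ref{pot}), the potential $U_{k+1}=U_k-\Psi$ satisfies {\bf F2}. This completes the induction. All error bounds above are uniform in $\beta$, and so is the meaning of ``large torus''.

\section{Diffraction}

Fix $\beta$ and any admissible sequence $(\Sigma_k)$. By (\ref{tail}), the limit $f=\lim f_k$ exists. It has an extension $F$ to $[0,2]$ whose $C^2$-distance from $\beta\varepsilon t^2-t\log2$ is $O(e^{-\beta/20})$. Any such extension is strictly convex, with its minimum at a point
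\begin{equation}\label{u}
 u=(1+o(1))\,\frac{\log2}{2\varepsilon}\,T\qquad(T\to0).
\end{equation}
No point of $\KK$ lies strictly between $u$ and a minimizer of $f$ on $\KK$. So all minimizers $a$ have the same wave number $\alpha_a=A(u)$. We put $\alpha(T)=A(u)$ and $q=(\alpha(T),\xi,0,\dots,0)$.

Let us first identify the free energy. Wrap a supertile of side $L$, compatible with $a$, around the torus, and apply the first $k$ rounds of repairs. The result $y_a\in Y_k$ has its defects and changes within a distance of the seams that is bounded for fixed $k$. By {\bf F2} and {\bf M1},
\begin{equation}\label{test}
 f_k(a)=-\lim_{L\to\infty}L^{-d}\log W_k(y_a).
\end{equation}

For arbitrary $y\in Y_k$, put $m(y)=m_k(D(y))$ and $\Delta(y)=\sum_Q|Q|\Delta_k(a(Q))$, the sum running over all pieces. There are at most $(L/\ell_k)^d$ pieces of the top level. By {\bf F2}, {\bf M1}, {\bf I1} and (\ref{wit}),
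\begin{equation}\label{global}
 -\log W_k(y)\ge L^d\min f_k+\frac{\Delta(y)+\beta m(y)}2-C(\beta\varepsilon+1)\Bigl(m(y)+\frac{N_{10k}^dL^d}{\ell_k^d}\Bigr).
\end{equation}
With {\bf I3}, this gives numbers $\eta_k>0$, tending to $0$, such that on large tori
\[
 \sum_{y\in Y_k}W_k(y)\,e^{m(y)+\Delta(y)/2}\le\exp\bigl(-L^d(\min f_k-\eta_k)\bigr).
\]
The partition function is $\sum_yW_k(y)$, and (\ref{test}) bounds it from below. It follows that
\begin{equation}\label{psi}
 \psi(\beta)=\min_{\KK}f .
\end{equation}

It also follows, by Markov's inequality, that the Gibbs measure of the torus satisfies
\begin{equation}\label{typ}
 m(x^k)+\Delta(x^k)/2\le3\eta_kL^d
\end{equation}
outside an event whose probability is exponentially small in $L^d$. By {\bf F1} and the bound $\binom Mi\le(eM/i)^i$, the probability of at least $3\rho_jL^d$ marks of scale $j$ is at most $(e/3)^{3\rho_jL^d}$. So, outside another exponentially small event, $x$ and $x^k$ differ on a proportion of sites that is at most $\sum_j3\rho_j\ell_{j+1}^d\le1/200$.

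Now fix $R$, and put
\[
 G_R(x)=\Bigl|R^{-d}\sum_{v\in[0,R)^d}g(x_v)e^{-2\pi i\,q\cdot v}\Bigr| .
\]
Consider an $x$ outside the two exceptional events. By (\ref{typ}), the density of defects of $x^k$ tends to $0$ as $k\to\infty$. By {\bf T3}, all but a vanishing proportion of the cubes of side $R$ then lie within a single piece $Q$. Further, $\Delta_k$ converges uniformly to the continuous function $f-\min f$, which vanishes only where $q_a=q$. So (\ref{typ}) shows that $q_{a(Q)}$ is as close to $q$ as we wish on all but a vanishing proportion of the torus.

By {\bf L2}, the scattering strengths of $x^k$ on each supertile $Q$ differ by at most $1/100$, on average, from a plane wave with wave vector $q_{a(Q)}$. Passing from $x^k$ to $x$ adds at most $1/100$ on average over the torus. Hence, for a sufficiently large fixed $k$, the average of $G_R(S_vx)$ over the torus is at least $0.96$.

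Let $\mu$ be a translation invariant Gibbs state. By the Gibbs property, its marginal on $[0,L)^d$ has density at most $e^{O(L^{d-1})}$ with respect to the torus measure. So the exceptional events have $\mu$-probability tending to $0$, and translation invariance yields $\int G_R\,d\mu\ge0.96$. As this holds for every $R$,
\[
 \hat\gamma(\{q\})=\lim_{R\to\infty}\int G_R^2\,d\mu\ge0.96^2>9/10 .
\]
This proves part (i) of the theorem. Translation invariant Gibbs states exist, and a probability measure has at most one atom of this size. So $\alpha(T)$ does not depend on the choice of $(\Sigma_k)$ or of $F$.

\section{The staircase}

It remains to compare different temperatures, which we indicate by superscripts. Suppose that the same sets $\Sigma_0,\dots,\Sigma_{k-1}$ are admissible throughout an interval of inverse temperatures of length at most $1$. Then $\log W_k(y)$ is convex in $\beta$, so $f_k^\beta(a)$ is concave by (\ref{test}). Moreover,
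\[
 -\frac{d}{d\beta}\log W_k(y)=H(y)+\sum_v\EE_{S_vy}O ,
\]
where $O$ is the total change of $H$ caused by the excitations based at $0$. By {\bf F1}, its $L^2$-norm is at most $C\sum_j\ell_{j+1}^d\sqrt{\rho_j}\le Ce^{-\beta/16}$. Integrate (\ref{loc}) over $\beta$, and apply (\ref{pot}), (\ref{test}) and {\bf M2}. For $\beta,\beta'$ in the interval, this gives
\begin{equation}\label{lip}
 \|f_k^{\beta'}-f_k^\beta-(\beta'-\beta)\varepsilon t^2\|_*\le e^{-\beta/20}|\beta'-\beta| .
\end{equation}
In particular, $\Delta_k$ changes by at most $2|\beta'-\beta|$, while $\tau_k\ge\beta\delta_k/100$. So the set $\Sigma_k$ that is standard at $\beta$ stays admissible at all $\beta'$ of the interval with $|\beta'-\beta|\le\delta_k$.

\medskip\noindent\emph{The motion of the peak.} Let $\delta_{k+1}<|\beta'-\beta|\le\delta_k$ for some $k\ge0$. Use the standard sets at $\beta$. By induction, $\Sigma_0,\dots,\Sigma_k$ are admissible between $\beta$ and $\beta'$. Keep them at $\beta'$, and continue there in the standard way. Then (\ref{lip}) for $f_{k+1}$, together with (\ref{tail}), gives
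\[
 \|f^{\beta'}-f^\beta-(\beta'-\beta)\varepsilon t^2\|_*=O(e^{-\beta/20})\,|\beta'-\beta| .
\]
Choose extensions $F$ of $f^\beta$ and $\tilde F$ of $f^{\beta'}$ that obey the same bound in the $C^2$-norm, and let $u$ and $\tilde u$ be their minimizers. With $o(1)$ referring to $T\to0$, we find from (\ref{u}) that
\[
 \tilde F'(u)=(1+o(1))(\beta'-\beta)\,T\log2,\qquad \tilde F''=(1+o(1))\,2\beta\varepsilon .
\]
Therefore, with $T'=1/\beta'$,
\[
 \tilde u-u=(1+o(1))\,\frac{\log2}{2\varepsilon}\,(T'-T).
\]
Now $A$ is nondecreasing and $1$-Lipschitz, and any two temperatures are joined by finitely many such steps. So $\alpha$ is nondecreasing, with Lipschitz constant at most $(1+o(1))(\log2)/(2\varepsilon)$ on $(0,T)$. By (\ref{u}) and $A(t)/t\to1$, the ratio $\alpha(T)/T$ tends to $(\log2)/(2\varepsilon)$.

The derivative of a Lipschitz function vanishes almost everywhere on each level set, hence almost everywhere on the set where $\alpha$ is rational. Since $\alpha(T)=\int_0^T\alpha'$, the complement of that set in $(0,T)$ has measure at least $(1-o(1))T$. This proves (ii).

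\medskip\noindent\emph{The steps.} Let $(t_-,t_+)$ be the gap of $\KK$ that belongs to a small dyadic value, and put
\[
 J_k(\beta)=\frac{f_k^\beta(t_+)-f_k^\beta(t_-)}{t_+-t_-} .
\]
The function $J_0$ vanishes at $\beta_0=\log2/(\varepsilon(t_++t_-))$, which is large. By (\ref{lip}), each $J_k$ increases with slope at least $1/(2\beta_0)$ on any subinterval of $[\beta_0-\delta_0,\beta_0+\delta_0]$ on which $\Sigma_0,\dots,\Sigma_{k-1}$ are fixed and admissible.

Suppose that these sets are admissible on $I_k=[\beta_k-\delta_k,\beta_k+\delta_k]$, and that $J_k(\beta_k)=0$. Let $\Sigma_k$ be standard at $\beta_k$. It is then admissible on $I_k$. By (\ref{tail}) and the bound on the slope, $J_{k+1}$ has a zero $\beta_{k+1}$ within $\delta_k/10$ of $\beta_k$. Thus $I_{k+1}\subset I_k$, and we can continue. The $\beta_k$ converge to some $\beta_*$ with $|\beta_*-\beta_k|\le\delta_k/5$. At $\beta_*$, all the $\Sigma_k$ are admissible, and $f(t_-)=f(t_+)$. By strict convexity, $u$ lies in the open gap, and both $t_\pm$ minimize $f$ on $\KK$.

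Put $h=\delta_k/2$, so that $[\beta_*-h,\beta_*+h]\subset I_k$. On this interval, keep $\Sigma_0,\dots,\Sigma_{k-1}$ and continue in the standard way. By (\ref{lip}) and (\ref{tail}), $\|f^\beta-f^{\beta_*}\|_*=O(h)$. For large $k$, the minimizers of suitable extensions therefore stay in the gap, and $\alpha$ is constant near $1/\beta_*$.

Finally, (\ref{psi}) and (\ref{tail}) give $J_k(\beta_*)=O(h^2)$ and
\begin{align*}
 \psi(\beta_*+h)&\le f_k^{\beta_*+h}(t_-)+O(h^2),\\
 \psi(\beta_*-h)&\le f_k^{\beta_*-h}(t_+)+O(h^2)\le f_k^{\beta_*-h}(t_-)-\frac{t_+-t_-}{2\beta_0}\,h+O(h^2).
\end{align*}
Add these, and use the concavity of $f_k^\beta(t_-)$ and $f_k^{\beta_*}(t_-)=\psi(\beta_*)+O(h^2)$. The result is
\[
 \psi(\beta_*+h)+\psi(\beta_*-h)-2\psi(\beta_*)\le-\frac{t_+-t_-}{2\beta_0}\,h+O(h^2).
\]
Letting $k\to\infty$ shows that $\psi$ is not differentiable at $\beta_*$.

If $\alpha$ is not locally constant at a small temperature, every neighbourhood of that temperature contains the whole preimage of some dyadic value, and hence a point where $\psi$ is not differentiable. So $\psi$ is not analytic there. These temperatures have positive measure, since $\alpha$ is Lipschitz and not constant near $0$. This proves (iii), and completes the proof of the theorem.

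\section{Comments}

The mechanism is a competition within a Cantor set of perfect structures. The structure with parameter $t$ has energy $\varepsilon t^2$ and entropy $t\log2$ per site, and the temperature selects among them. The usual argument against Bragg peaks in a planar floating phase assumes that the phase of the wave can be bent gradually, at an elastic cost. Here the wave number is stored in digits that neighbouring supertiles must share. It can change continuously with the temperature, although it cannot change from place to place without defects. The $2$-adic part of the structure thus protects the part on the circle.

The fixed component $\xi$ of the wave vector spreads the phases evenly over every wave cell, whatever the value of $\alpha$. This removes all resonances between the wave and the hierarchy. It also shows that no pure phase below $T_0$ is periodic under a lattice of full rank. Indeed, such a phase would have decaying correlations \cite{Georgii}, and the average of its translates would have Bragg peaks at rational points only.

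We have not classified the Gibbs states, nor determined the rest of their diffraction. The number of species is enormous, and the theorem says nothing about simple models such as the axial next-nearest neighbour Ising model of \cite{FiS}. We also do not know whether the steps can be removed, so that a Bragg peak moves smoothly and strictly monotonically over a whole interval of temperatures.

\end{document}
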